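\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{A Caffarelli theorem without convexity, and Lipschitz maps onto balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove dimension-free Lipschitz bounds for Brenier maps between measures satisfying no convexity or continuity assumption. The price is that an arbitrarily small fraction of the source is discarded; the whole target is still reached. As a consequence, every subset of $\R^d$ of positive measure can be mapped onto a ball by a Lipschitz map, which solves Laczkovich's problem in all dimensions. We also obtain a short proof that every Lebesgue null set consists of non-differentiability points of some Lipschitz map from $\R^d$ to itself. The main argument applies the Knaster--Kuratowski--Mazurkiewicz lemma to translated Laguerre cells.
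\end{abstract}

\maketitle

\section{Introduction}

This paper is about what remains of the Caffarelli contraction theorem when its convexity assumptions are dropped. We write $\gamma_d$ for the standard Gaussian measure on $\R^d$, and $\C_L$ for the set of $L$-Lipschitz maps $\R^d\to\R^d$ that are gradients of convex functions. We start from the following form of the theorem, taken from \cite{FGP20}.

\begin{thm}[Caffarelli \cite{Caf00}]\label{thm:caf}
Let $V,W$ be convex. Suppose that $\mu=e^{V}\gamma_d$ is a probability measure with finite second moment and that $\nu=e^{-W}\gamma_d$ is a compactly supported probability measure. Then $T_\#\mu=\nu$ for some $T\in\C_1$.
\end{thm}

Much work has gone into weakening these hypotheses while keeping a bound that does not depend on $d$. Compactly supported perturbations are treated in \cite{CFJ17}. Log-Lipschitz perturbations are treated in \cite{FMS24} for the heat flow map, and by Gw\'o\'zd\'z \cite{Gwo26a} for the Brenier map; see also \cite{Gwo26b} for compactly supported log-concave targets. All these results need convexity or a modulus of continuity, and some such assumption is unavoidable. Dymond, Kalu\v{z}a and Kopeck\'a \cite{DKK18} found continuous positive densities on the unit square that no Lipschitz map sends to the uniform measure on the square.

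We show that the obstruction disappears if the equation $T_\#\mu=\nu$ is replaced by the inequality between measures
\begin{equation}\label{eq:dom}
T_\#\mu\geq(1-\ep)\,\nu .
\end{equation}
For $T\in \C_L$, this says that $T$ is the Brenier map from a probability measure $\mu'\leq \mu/(1-\ep)$ onto \emph{exactly} $\nu$: take $\mu'=\frac{d\nu}{dT_\#\mu}(T)\,\mu$. It is much more than the Lusin-type fact that a Brenier map is Lipschitz outside a small set, since removing such a set from the source also removes a part of the target.

For a nonempty compact set $K\subset\R^d$, let $h_K(x)=\max_{y\in K}x\cdot y$ be its support function and $w(K)=\int h_K\,d\gamma_d$ its Gaussian mean width. In our first result the target is an arbitrary compactly supported measure, and the source only has to be bounded from above.

\begin{thm}\label{thm:main}
Let $\mu,\nu$ be probability measures on $\R^d$, with $\nu$ supported in a compact set $K$ and $\mu\leq f\,dx$ for some $f\in W^{1,1}(\R^d)$. For every $L>0$ there exists $T\in\C_L$, with values in $\conv K$, such that
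\[
T_\#\mu\geq\Big(1-\frac1L\int h_K(-\nabla f)\,dx\Big)\nu .
\]
In particular, if $\mu\leq\Lambda\gamma_d$, then $T_\#\mu\geq(1-\Lambda w(K)/L)\,\nu$.
\end{thm}

The constant in front of $w(K)$ is optimal (Remark \ref{rem:sharp}). The second result needs no compactness. It covers measurable perturbations of any log-concave measure, including those of Holley--Stroock type.

\begin{thm}\label{thm:pert}
Let $m$ be an absolutely continuous log-concave probability measure on $\R^d$, and let $\mu=fm$ and $\nu=gm$ be probability measures.
\begin{enumerate}
\item Let $L>1$ and $p=L/(L-1)$. If $g\in L^p(m)$, there exists $T\in\C_L$ such that
\[
T_\#m\geq \nu/\|g\|_{L^p(m)} .
\]
\item Let $\Lambda>1$ and $\ep\in(0,1)$. If $1/\Lambda\leq f\leq\Lambda$ and $g\leq\Lambda$, then \eqref{eq:dom} holds for some $T\in\C_L$ with
\[
L=1+\frac{6\Lambda\log\Lambda}{\ep}.
\]
\end{enumerate}
\end{thm}

If the source is carried by a compact set $E$, then \eqref{eq:dom} forces $T(E)$ to contain the support of $\nu$. This connects the contraction theorem with a problem of Laczkovich \cite{Lac91}: \emph{can every subset of $\R^d$ of positive Lebesgue measure be mapped onto a ball by a Lipschitz map?} The case $d=1$ is elementary. The case $d=2$ was settled by Preiss, see \cite{ACP05,Mat97}, and Jones observed that it also follows from a theorem of Uy \cite{Uy79} in complex analysis. These proofs are specific to the plane. As far as we know the problem has remained open for $d\geq3$; see \cite{ACP10}, and \cite{KMZ14} for maps onto cubes of lower dimension. We answer it positively, with two quantitative statements. The Lebesgue measure of $E$ is denoted by $|E|$.

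\begin{thm}\label{thm:lacz}
Let $E\subset\R^d$ be measurable, with $|E|>0$.
\begin{enumerate}
\item If $K$ is compact and convex and $w(K)<\gamma_d(E)$, there exists $T\in\C_1$ such that $T(E)=K$. In particular, $E$ is mapped onto the closed unit ball by the Lipschitz gradient of a convex function.
\item If $|E|<\infty$, there is a $1$-Lipschitz map sending $E$ onto a ball of volume at least $c_d|E|$, where $c_d>0$ depends only on $d$.
\end{enumerate}
\end{thm}

A contraction does not increase volume, so Item (2) is optimal up to the value of $c_d$. The same maps give the converse of Rademacher's theorem.

\begin{thm}\label{thm:null}
For every Lebesgue null set $N\subset\R^d$, there is a Lipschitz map $F:\R^d\to\R^d$ that is differentiable at no point of $N$.
\end{thm}

This statement is due to Zahorski \cite{Zah46} for $d=1$ and to Alberti, Cs\"ornyei and Preiss \cite{ACP05,ACP10} for $d=2$. For $d\geq3$ it was announced by Cs\"ornyei and Jones in 2011, and we do not know of a published proof; our contribution is the proof and not the statement. The version in which $F$ is non-differentiable almost everywhere for a given singular measure follows from \cite{AM16,DPR16}. The dimension of the target cannot be lowered \cite{Pre90,PS15}.

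Let us compare our approach with that of Fathi, Gozlan and Prod'homme \cite{FGP20}. They deduce Theorem \ref{thm:caf} from a characterization of the maps of $\C_1$ due to Gozlan and Juillet \cite{GJ20}, together with a fixed point argument that preserves convexity. When the Brenier map is not a contraction, the results of \cite{GJ20} keep the source and replace the target by a measure that is smaller for the convex order. We keep the target and trim the source. Our maps belong to $\C_L$ by construction, and a fixed point argument is used to distribute the mass correctly.

Section 2 introduces translated Laguerre cells, states the key theorem about them, and derives Theorems \ref{thm:main} and \ref{thm:lacz}. The remaining proofs are in Section 3.

\section{Translated Laguerre cells and main results}

\subsection{Translated cells and their volume}

We use standard facts on Moreau envelopes, for which we refer to \cite{BC17}. If $v$ is a proper lower semicontinuous convex function and $s>0$, then
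\[
v_s(x)=\inf_{z}\Big\{v(z)+\frac{|x-z|^2}{2s}\Big\}
\]
satisfies $\nabla v_s\in\C_{1/s}$, and
\begin{equation}\label{eq:moreau}
\nabla v_s(x)=y\quad\Longleftrightarrow\quad y\in\partial v(x-sy).
\end{equation}
This is Minty's parametrization of a monotone graph. Moreover, every $T\in\C_1$ satisfies
\begin{equation}\label{eq:firm}
(T(x)-T(x'))\cdot(x-x')\geq|T(x)-T(x')|^2,\qquad x,x'\in\R^d.
\end{equation}

\begin{defi}
Let $Y=\{y_1,\dots,y_n\}$ consist of $n$ distinct points of $\R^d$, and let $t$ belong to the simplex $\Delta=\{t\in[0,1]^n:\sum t_i=1\}$. The Laguerre cells of $(Y,t)$ are the sets
\[
C_i(t)=\{z\in\R^d:\ t_ie^{z\cdot y_i}\geq t_je^{z\cdot y_j}\text{ for all }j\}.
\]
For $s>0$, the sets $C_i(t)+sy_i$ are called the translated cells. Their union is denoted by $D_s(Y,t)$.
\end{defi}

The cells $C_i(t)$ cover $\R^d$ and overlap in null sets, and $C_i(t)$ is empty when $t_i=0$. The convex function $v(z)=\log\max_i t_ie^{z\cdot y_i}$ has $y_i$ as a subgradient at every point of $C_i(t)$, and all its subgradients lie in $\conv Y$. By \eqref{eq:moreau}, the map $T=\nabla v_s$ satisfies
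\begin{equation}\label{eq:cells}
T\in\C_{1/s},\qquad T(\R^d)\subset\conv Y,\qquad T=y_i\ \text{ on }C_i(t)+sy_i .
\end{equation}
In particular the translated cells are pairwise disjoint.

Translation opens gaps between the cells. The next lemma bounds the size of these gaps independently of the number of cells and of the weights.

\begin{lem}\label{lem:volume}
Let $K$ be compact, $Y\subset K$ finite, $t\in\Delta$ and $s>0$.
\begin{enumerate}
\item If $0\in K$ and $f\in W^{1,1}(\R^d)$, then
\[
\int_{\R^d\setminus D_s(Y,t)}f\,dx\leq s\int h_K(-\nabla f)\,dx .
\]
\item If $Q$ is compact, then $|D_1(Y,t)\cap(K+Q)|\geq|Q|$.
\end{enumerate}
\end{lem}

\subsection{Balancing the cells}

The key step is that a lower bound on the total mass of the translated cells, uniform in the weights, can be shared among the cells in any prescribed proportions.

\begin{thm}\label{thm:key}
Let $\mu$ be a finite Borel measure on $\R^d$, let $K$ be compact, and let $s,c>0$. Assume that
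\[
\mu(D_s(Y,t))\geq c\qquad\text{for all nonempty finite }Y\subset K\text{ and all }t\in\Delta .
\]
Then for every probability measure $\nu$ on $K$ there exists $T\in\C_{1/s}$, with values in $\conv K$, such that $T_\#\mu\geq c\,\nu$.
\end{thm}

For $s=0$, choosing weights so that Laguerre cells have prescribed masses is the classical solution of the semi-discrete transport problem \cite{AHA98}, where one optimizes a concave dual functional. With translated cells the total mass depends on the weights, and we use a topological argument instead.

Lemma \ref{lem:volume} and Theorem \ref{thm:key} are proved in Section \ref{sec:proofs}. We first draw their consequences.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $P=\int h_K(-\nabla f)\,dx$. Since $\int\nabla f\,dx=0$, this number does not change when $K$ is translated, and $\C_L$ is stable under the addition of constant vectors. So we may assume that $0\in K$. If $P\geq L$, a constant map works. Otherwise, Item (1) of Lemma \ref{lem:volume} gives
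\[
\mu(D_{1/L}(Y,t))\geq1-P/L
\]
for all $Y\subset K$ and $t$, and Theorem \ref{thm:key} applies. When $f$ is the density of $\Lambda\gamma_d$, one has $-\nabla f(x)=xf(x)$ and $P=\Lambda w(K)$.
\end{proof}

\begin{remark}\label{rem:sharp}
Take $d=1$, $\mu=\gamma_1$, $K=\{-1,1\}$ and $\nu=\frac12(\delta_{-1}+\delta_1)$. Let $T$ be any $L$-Lipschitz map satisfying \eqref{eq:dom}. The sets $\{T=1\}$ and $\{T=-1\}$ have measure at least $(1-\ep)/2$ and are at distance at least $2/L$ from each other. The Gaussian isoperimetric inequality then gives $\ep\geq\gamma_1([-1/L,1/L])$, which is equivalent to $w(K)/L$ as $L\to\infty$.
\end{remark}

\subsection{From measures to sets}

We will use the following observation twice. Let $\mu$ be carried by a compact set $E$, let $\nu$ have support equal to a compact convex set $K$, and let $T:\R^d\to K$ be continuous with $T_\#\mu\geq c\nu$ for some $c>0$. Then $T(E)$ is a compact set of full $\nu$-measure, so that
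\begin{equation}\label{eq:onto}
T(E)=T(\R^d)=K .
\end{equation}

\begin{prop}\label{prop:sets}
Let $K,Q$ be compact, with $K$ convex. If $E\subset K+Q$ is compact and $|E|>|K+Q|-|Q|$, there exists $T\in\C_1$ satisfying \eqref{eq:onto}.
\end{prop}

\begin{proof}
By Item (2) of Lemma \ref{lem:volume},
\[
|E\cap D_1(Y,t)|\geq|Q|-|(K+Q)\setminus E|>0
\]
for all finite $Y\subset K$ and all $t$. Apply Theorem \ref{thm:key} to $\mu=\mathbf 1_E\,dx$ and to any $\nu$ with support $K$.
\end{proof}

To treat sets that are very spread out, we first fold them into a cube. The next lemma is also proved in Section \ref{sec:proofs}.

\begin{lem}\label{lem:fold}
There is $\theta_d\in(0,1)$ with the following property. For every compact $E\subset\R^d$ with $|E|>0$, there are a cube $J=[0,\ell]^d$ and a $1$-Lipschitz map $\Phi:\R^d\to J$ such that
\[
|\Phi(E)|\geq\theta_d|J|\qquad\text{and}\qquad|\Phi(E)|\geq2^{-d-1}|E| .
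\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:lacz}]
(1) Choose a compact set $E'\subset E$ with $\gamma_d(E')>w(K)$. Apply Theorem \ref{thm:main} with $\mu=\gamma_d(\,\cdot\,|E')$, $\Lambda=1/\gamma_d(E')$, $L=1$ and any $\nu$ with support $K$. By \eqref{eq:onto}, $T(E')=T(\R^d)=K$, hence $T(E)=K$. For the last assertion, take for $K$ a small ball and multiply $T$ by a constant.

(2) Choose a compact set $E'\subset E$ with $|E'|\geq|E|/2$, and let $\Phi$ and $J$ be given by Lemma \ref{lem:fold} for $E'$. Put $\kappa=\theta_d/(2d)$, $K=\kappa J$ and $Q=(1-\kappa)J$. Then $K+Q=J$ and
\[
|J|-|Q|\leq d\kappa|J|<|\Phi(E')| .
\]
Proposition \ref{prop:sets} gives a contraction $T$ such that $T\circ\Phi$ maps both $E'$ and $\R^d$, hence also $E$, onto $K$. The cube $K$ has volume at least $\kappa^d2^{-d-2}|E|$. It remains to compose with the nearest point projection onto the ball inscribed in $K$.
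\end{proof}

When $Q$ is small and $E$ fills almost all of $K+Q$, the map of Proposition \ref{prop:sets} is close to the identity and crushes the complement of $E$. This is the starting point of the proof of Theorem \ref{thm:null}. Let $\W$ be the convex set of symmetric matrices $W$ with $0\leq W\leq I$.

\begin{lem}\label{lem:field}
Let $K$ be a closed cube, let $\delta>0$, and let $U\subset\R^d$ be open with $|U|<\delta^d$. There is a $1$-Lipschitz map $V:\R^d\to\R^d$ such that
\[
|V|\leq2\delta\sqrt d\ \text{ on }K,\qquad DV\in\W\ \text{ a.e.},\qquad\dv V\geq1\ \text{ a.e. on }U .
\]
\end{lem}

Small Lipschitz fields with large divergence on a given small set have been studied for their own sake, see \cite{ACP05,FK19} for the plane, and we claim no priority for this lemma.

\begin{proof}
We may assume that $K=[0,\ell]^d$. Let $Q=[0,\delta]^d$ and $E=(K+Q)\setminus U$. Proposition \ref{prop:sets} gives $T=\nabla\phi\in\C_1$ satisfying \eqref{eq:onto}. Put $V=\mathrm{Id}-T$. Then $DV=I-D^2\phi\in\W$ almost everywhere, and $V$ is $1$-Lipschitz.

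Each point of $T(U)$ has a preimage in $U$ and another one in $E$. So it either lies on $\partial K$, or is an interior point of $K$ at which the Legendre transform $\phi^*$ has two subgradients. Hence $|T(U)|=0$. By the area formula, $\det DT=0$ almost everywhere on $U$. At such points $DV$ has the eigenvalue $1$, so $\dv V\geq1$.

Finally, let $y\in K$ and choose $x\in E$ with $T(x)=y$. We claim that $V(x)\in Q$. Fix a coordinate $i$. If $y_i=\ell$, then $V_i(x)=x_i-\ell\leq\delta$. Otherwise, let $y'$ be obtained from $y$ by changing its $i$-th coordinate to $\ell$, and choose $x'\in E$ with $T(x')=y'$. By \eqref{eq:firm}, $(V(x)-V(x'))\cdot(y-y')\geq0$, so $V_i(x)\leq V_i(x')\leq\delta$. Using $0$ in place of $\ell$ gives $V_i(x)\geq0$, and the claim follows. Therefore
\[
|V(y)|\leq|V(x)|+|x-y|=2|V(x)|\leq2\delta\sqrt d. \qedhere
\]
\end{proof}

We end this section with some limitations and questions. Inequality \eqref{eq:dom} transfers tail bounds for Lipschitz functions from $\mu$ to $\nu$. It gives no upper bound on $T_\#\mu$, so it does not by itself transfer Poincar\'e or logarithmic Sobolev inequalities. The loss $\ep$ cannot be removed from Theorems \ref{thm:main} and \ref{thm:pert}, by Remark \ref{rem:sharp} and \cite{DKK18}. We do not know whether it can be removed from Item (2) of Theorem \ref{thm:pert}, with a dimension-free constant, when $\mu=m=\gamma_d$ is replaced by a Gaussian source of higher dimension and $g$ is also bounded from below. We have not tried to optimize the constant $c_d$ of Theorem \ref{thm:lacz}, and it would be interesting to know whether it can be taken of the form $c^d$.

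\section{Proofs}\label{sec:proofs}

\subsection{Translated cells}

We begin with a compactness statement.

\begin{lem}\label{lem:limit}
Let $\mu_n\to\mu$ and $\nu_n\to\nu$ weakly, where $\mu_n,\mu$ are finite measures and $\nu_n,\nu$ are probability measures. Let $L_n\to L$ and $c>0$. If $T_n\in\C_{L_n}$ and $(T_n)_\#\mu_n\geq c\,\nu_n$, then a subsequence of $(T_n)$ converges locally uniformly to a map $T\in\C_L$ such that $T_\#\mu\geq c\,\nu$.
\end{lem}

\begin{proof}
By tightness there is a ball $B$ such that $c\,\nu_n(B)>\mu_n(\R^d\setminus B)$ for all $n$. So $T_n$ sends some point of $B$ into $B$, and the Arzel\`a--Ascoli theorem gives a locally uniform limit $T$ along a subsequence. The potentials of the $T_n$, normalized to vanish at $0$, converge as well, so $T\in\C_L$. For $u\geq0$ bounded and continuous, the inequality $\int u(T_n)\,d\mu_n\geq c\int u\,d\nu_n$ passes to the limit.
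\end{proof}

We use the lemma of Knaster, Kuratowski and Mazurkiewicz \cite{KKM29} in the following form. \emph{Let $F_1,\dots,F_n$ be closed subsets of $\Delta$. If every $t\in\Delta$ belongs to some $F_i$ with $t_i>0$, then the sets $F_i$ have a common point.}

\begin{proof}[Proof of Theorem \ref{thm:key}]
By Lemma \ref{lem:limit}, we may assume that $\nu=\sum_{i=1}^n\nu_i\delta_{y_i}$, with distinct points $y_i\in K$ and $\nu_i>0$. Let $Y=\{y_1,\dots,y_n\}$ and
\[
F_i=\{t\in\Delta:\ \mu(C_i(t)+sy_i)\geq c\,\nu_i\}.
\]
The set $\{(t,z):z\in C_i(t)\}$ is closed. Since $\mu$ is finite, Fatou's lemma shows that $t\mapsto\mu(C_i(t)+sy_i)$ is upper semicontinuous. Thus $F_i$ is closed.

For every $t\in\Delta$, the cells with $t_i=0$ are empty, so
\[
\sum_{i:\,t_i>0}\mu(C_i(t)+sy_i)=\mu(D_s(Y,t))\geq c\geq\sum_{i:\,t_i>0}c\,\nu_i .
\]
Hence $t\in F_i$ for some $i$ with $t_i>0$. It follows that there is a point $t\in\bigcap_iF_i$. For these weights, the map $T$ of \eqref{eq:cells} satisfies $\mu(T^{-1}\{y_i\})\geq c\,\nu_i$ for all $i$.
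\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:volume}]
Write $C_i=C_i(t)$.

(1) The function
\[
G(\sigma)=\sum_i\int_{C_i}f(z+\sigma y_i)\,dz
\]
is of class $C^1$, with $G(0)=\int f\,dx$ and $G(s)=\int_{D_s(Y,t)}f\,dx$. For $\sigma>0$ the sets $C_i+\sigma y_i$ are disjoint, and $h_K\geq0$ because $0\in K$. Therefore
\[
-G'(\sigma)=\sum_i\int_{C_i+\sigma y_i}(-\nabla f)\cdot y_i\,dx\leq\int h_K(-\nabla f)\,dx .
\]
Integrating over $[0,s]$ gives the claim.

(2) The sets $(C_i\cap Q)+y_i$ are disjoint and contained in $D_1(Y,t)\cap(K+Q)$. Their volumes add up to $|Q|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fold}]
We average over lattices. Let $a>0$, let $O$ be uniformly distributed on the orthogonal group, and let $r$ be independent of $O$, with density proportional to $r^{d-1}$ on $[a,2a]$. For $k\in\Z^d\setminus\{0\}$, the vector $rOk$ is uniformly distributed on the shell $\{a|k|\leq|v|\leq2a|k|\}$. For every $R>0$,
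\[
\sum_{k\in\Z^d:\ R/2\leq|k|\leq R}|k|^{-d}\leq6^d .
\]
So the sum over $k\neq0$ of the densities of the vectors $rOk$ is bounded by $A_d\,a^{-d}$, where $A_d$ depends only on $d$.

Put $n(x)=\#\{k\in\Z^d:x+rOk\in E\}$. Since $\int|E\cap(E-v)|\,dv=|E|^2$,
\[
\E\int_En\,dx=|E|+\sum_{k\neq0}\E\,|E\cap(E-rOk)|\leq|E|+A_d\,a^{-d}|E|^2 .
\]
Choose $a^d=A_d|E|$, and fix $r$ and $O$ for which $\int_En\,dx\leq2|E|$. After rotating $E$, we may assume that $O=I$. By the Cauchy--Schwarz inequality, the projection of $E$ on the torus $\R^d/r\Z^d$ has volume
\[
\int_E\frac{dx}{n(x)}\geq\frac{|E|}2 .
\]

Let $J=[0,r/2]^d$ and $\Phi(x)=(\dist(x_i,r\Z))_{i\leq d}$. This map is $1$-Lipschitz and factors through the torus. The torus is a union of $2^d$ cubes, each of which is sent isometrically onto $J$. Hence $|\Phi(E)|\geq2^{-d-1}|E|$. Finally, $|J|\leq a^d=A_d|E|$, which gives the other bound.
\end{proof}

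\subsection{Perturbations of a log-concave measure}

The tool here is McCann's displacement interpolation \cite{McC97}, which is the continuous counterpart of translating the cells. The computation in the next lemma is the one behind his proof of the Pr\'ekopa--Leindler inequality.

\begin{lem}\label{lem:mccann}
Let $m$ be as in Theorem \ref{thm:pert}, and let $am$ and $bm$ be probability measures with $a>0$. Let $S=\nabla\psi$ be the gradient of a convex function that sends $am$ to $bm$ \cite{McC95}. For $\tau\in(0,1)$, put $S_\tau=(1-\tau)\mathrm{Id}+\tau S$. Then there exists $T\in\C_{1/\tau}$ such that $T\circ S_\tau=S$ holds $m$-almost everywhere. Moreover, for every Borel function $H\geq0$,
\begin{equation}\label{eq:mccann}
\int H\,dm\geq\int H(S_\tau)\Big(\frac{a}{b(S)}\Big)^{\tau}dm .
\end{equation}
\end{lem}

\begin{proof}
We may take $\psi$ lower semicontinuous. Let $v(z)=(1-\tau)\psi(z/(1-\tau))$. Then $S(z)\in\partial v((1-\tau)z)$, so $T=\nabla v_\tau$ has the required property by \eqref{eq:moreau}.

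Let $\rho$ be the density of $m$. By \cite[Proposition 1.3 and Theorem 4.4]{McC97}, the measure $(S_\tau)_\#(am)$ has a density $\rho_\tau$, and for $m$-almost every $z$,
\[
(a\rho)(z)=(b\rho)(S(z))\det D^2\psi(z)=\rho_\tau(S_\tau(z))\det\big((1-\tau)I+\tau D^2\psi(z)\big).
\]
Here $D^2\psi$ is the Alexandrov Hessian. The last determinant is at least $(\det D^2\psi)^\tau$, and $\rho$ is log-concave. Hence
\[
\rho_\tau(S_\tau)\leq(a\rho)^{1-\tau}\,(b\rho)(S)^{\tau}\leq a^{1-\tau}\,b(S)^\tau\,\rho(S_\tau).
\]
It remains to insert this bound into
\[
\int H\,dm\geq\int_{\{\rho_\tau>0\}}H\rho\,dx=\int H(S_\tau)\frac{\rho(S_\tau)}{\rho_\tau(S_\tau)}\,a\,dm. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pert}]
In both parts, put $\tau=1/L$, $p=1/(1-\tau)$ and $b=g^p/\|g\|_p^p$, where norms are taken with respect to $m$. Note that $b^{1-\tau}=g/\|g\|_p$.

(1) Apply Lemma \ref{lem:mccann} with $a=1$ and $H=\mathbf 1_B\circ T$, where $B$ is a Borel set. This gives
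\[
m(T^{-1}B)\geq\int\mathbf 1_B(S)\,b(S)^{-\tau}\,dm=\int_Bb^{1-\tau}\,dm=\frac{\nu(B)}{\|g\|_p}.
\]

(2) The density $f$ is the limit in $L^1(m)$ of continuous probability densities with values in $[1/\Lambda_n,\Lambda_n]$, where $\Lambda_n\downarrow\Lambda$. By Lemma \ref{lem:limit}, we may therefore assume that $f$ is continuous.

We first look for a density $a$ such that the corresponding map $S$ satisfies
\begin{equation}\label{eq:fixed}
a=\frac{f(S_\tau)^p}{Z},\qquad Z=\int f(S_\tau)^p\,dm .
\end{equation}
Let $\mathcal A$ be the set of probability densities with respect to $m$ that take values in $[\Lambda^{-2p},\Lambda^{2p}]$. It is convex, compact and metrizable for the weak topology of $L^2(m)$. The right-hand side of \eqref{eq:fixed} defines a map from $\mathcal A$ to itself. Let us check that this map is continuous.

Let $a_n\to a$ weakly, and let $S^n$ and $S$ be the corresponding maps. All the measures involved have bounded second moments. By stability and uniqueness of optimal plans \cite[Theorems 5.20 and 9.4]{Vil09}, the measures $(\mathrm{Id},S^n)_\#(a_nm)$ converge weakly to $(\mathrm{Id},S)_\#(am)$. So, for every continuous $S':\R^d\to\R^d$,
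\[
\int\min(|S^n-S'|,1)\,a_n\,dm\longrightarrow\int\min(|S-S'|,1)\,a\,dm .
\]
We can take $S'$ arbitrarily close to $S$ in probability, and the $a_n$ are uniformly bounded from below. Hence $S^n\to S$ in $m$-probability, and $f(S^n_\tau)^p\to f(S_\tau)^p$ in $L^2(m)$. This proves continuity, and the Schauder--Tychonoff theorem gives a solution of \eqref{eq:fixed}.

For this solution, $f(S_\tau)\,a^\tau=Z^{1/p}a$. Taking $H=f\cdot(\mathbf 1_B\circ T)$ in \eqref{eq:mccann}, we get
\begin{equation}\label{eq:ratio}
\mu(T^{-1}B)\geq Z^{1/p}\int\mathbf 1_B(S)\,b(S)^{-\tau}a\,dm=\frac{Z^{1/p}}{\|g\|_p}\,\nu(B).
\end{equation}

It remains to estimate the constant. Put $u=3\log\Lambda/(L-1)=\ep/(2\Lambda)$. Since $a\geq\Lambda^{-2p}$, $b\leq\Lambda^p$ and $p\tau=1/(L-1)$, we have $(a/b(S))^\tau\geq e^{-u}$. Taking $H=\Lambda-f$ in \eqref{eq:mccann} gives
\[
\Lambda-1\geq e^{-u}\Big(\Lambda-\int f(S_\tau)\,dm\Big).
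\]
As $e^u-1\leq2u$, it follows that
\[
Z^{1/p}\geq\int f(S_\tau)\,dm\geq1-(\Lambda-1)(e^u-1)\geq1-\frac{\Lambda-1}{\Lambda}\,\ep .
\]
On the other hand, $\|g\|_p\leq\Lambda^{\tau}\leq e^u$, so $1/\|g\|_p\geq1-\ep/\Lambda$. The constant in \eqref{eq:ratio} is therefore at least $1-\ep$.
\end{proof}

\subsection{Null sets}

As in \cite{ACP10}, the map $F$ of Theorem \ref{thm:null} is a sum of small perturbations supported in smaller and smaller neighbourhoods of $N$. Each perturbation has to change the derivative on $N$ by a definite amount, while almost preserving the Lipschitz constant. The constraint $DV\in\W$ makes this possible, through the following inequality. Matrix norms are operator norms.

\begin{lem}\label{lem:matrix}
Let $M$ be a $d\times d$ matrix with $\|M\|\leq\lambda$, let $O$ be orthogonal, and put
\[
A(M,\lambda,O)=-M-(\lambda^2I-MM^{\mathsf T})^{1/2}O .
\]
\begin{enumerate}
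\item For every $W\in\W$, one has $\|M+A(M,\lambda,O)\,W\|\leq\lambda$.
\item There is a choice of $O$ for which all the singular values of $A(M,\lambda,O)$ are at least $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $R=-(\lambda^2I-MM^{\mathsf T})^{1/2}O$, so that $M+AW=M(I-W)+RW$. Since $MM^{\mathsf T}+RR^{\mathsf T}=\lambda^2I$, the $d\times2d$ matrix $(M\ R)$ has norm $\lambda$. Moreover $|(I-W)x|^2+|Wx|^2\leq|x|^2$ for all $x$, because the eigenvalues of $W$ lie in $[0,1]$.

(2) Write $M=PO$ with $P=(MM^{\mathsf T})^{1/2}$ and $O$ orthogonal. The singular values of $A$ are then of the form $\sigma+\sqrt{\lambda^2-\sigma^2}$, with $\sigma\in[0,\lambda]$.
\end{proof}

We will also use an elementary gluing fact.

\smallskip
\noindent(G) \emph{Let $G$ be a $\lambda$-Lipschitz map on a convex open set. Let $\tilde G$ be continuous and equal to $G$ outside an open subset $\Omega$. If $\tilde G$ is locally Lipschitz on $\Omega$, with $\|D\tilde G\|\leq\lambda$ almost everywhere on $\Omega$, then $\tilde G$ is $\lambda$-Lipschitz.}
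\smallskip

To see this, split a segment at its first and last points outside $\Omega$, if there are any.

The next lemma is a localized and smoothed version of Lemma \ref{lem:field}.

\begin{lem}\label{lem:local}
Let $N$ be a null set contained in an open set $\Omega$. Let $\omega:\Omega\to(0,\infty)$ be continuous, and let $\eta\in(0,1/2]$. There exist an open set $\Omega'$ with $N\subset\Omega'\subset\Omega$ and a locally Lipschitz map $V:\Omega\to\R^d$, smooth on $\Omega'$, such that
\[
|V|\leq\omega\ \text{ on }\Omega,\qquad\dist(DV,\W)\leq\eta\ \text{ a.e. on }\Omega,\qquad\dv V\geq\tfrac12\ \text{ on }\Omega'.
\]
\end{lem}

\begin{proof}
Let $(\chi_j)_{j\geq1}$ be a smooth locally finite partition of unity on $\Omega$, with $\supp\chi_j$ contained in a closed cube $K_j\subset\Omega$. The set $N$ has open neighbourhoods of arbitrarily small measure. So Lemma \ref{lem:field} provides open sets $U_j\supset N$ and Lipschitz maps $V_j$ such that $DV_j\in\W$ almost everywhere, $\dv V_j\geq1$ almost everywhere on $U_j$, and
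\[
|V_j|\leq\omega/2,\qquad|V_j|\,|\nabla\chi_j|\leq2^{-j-1}\eta\qquad\text{on }K_j .
\]
Put
\[
V^0=\sum_j\chi_jV_j,\qquad\Omega'=\Omega\setminus\bigcup_j(\supp\chi_j\setminus U_j).
\]
By local finiteness, $\Omega'$ is open, and it contains $N$. We have $|V^0|\leq\omega/2$ and
\[
DV^0=\sum_j\chi_jDV_j+\sum_jV_j\otimes\nabla\chi_j .
\]
The first sum belongs to $\W$, and has trace at least $1$ almost everywhere on $\Omega'$. The second has norm and trace at most $\eta/2$ in absolute value.

We now smooth $V^0$ on $\Omega'$. Let $(\zeta_k)_{k\geq1}$ be a smooth locally finite partition of unity on $\Omega'$, with compact supports. Let $V^k$ be a mollification of $V^0$ at a scale smaller than the distance from $\supp\zeta_k$ to the complement of $\Omega'$. We take this scale so small that, on $\supp\zeta_k$,
\[
|V^k-V^0|\leq\min\big(\omega/2,\ \dist(\cdot,\R^d\setminus\Omega')\big),\qquad|V^k-V^0|\,|\nabla\zeta_k|\leq2^{-k-1}\eta .
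\]
Define $V=\sum_k\zeta_kV^k$ on $\Omega'$ and $V=V^0$ on $\Omega\setminus\Omega'$. Then $V$ is continuous and $|V|\leq\omega$. On $\Omega'$,
\[
DV=\sum_k\zeta_kDV^k+\sum_k(V^k-V^0)\otimes\nabla\zeta_k .
\]
The conditions $\dist(\cdot,\W)\leq\eta/2$ and $\operatorname{tr}\geq1-\eta/2$ are convex, so they pass from $DV^0$ to the first sum. This gives the required bounds on $\Omega'$. Applying (G) on small balls shows that $V$ is locally Lipschitz on $\Omega$. Finally, $DV=DV^0$ almost everywhere on $\Omega\setminus\Omega'$, since the two maps agree there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:null}]
Put $\lambda_k=2-1/k$ and $\ep_k=(\lambda_{k+1}-\lambda_k)/2$ for $k\geq1$. Fix a sequence $(O_k)$ of orthogonal matrices that has every orthogonal matrix as a cluster point. We construct open sets $\Omega_1\supset\Omega_2\supset\dots\supset N$ and maps $F_k:\R^d\to\R^d$ such that $F_k$ is smooth on $\Omega_k$ and $\Lip(F_k)<\lambda_k$. We start with $\Omega_1=\R^d$ and $F_1=0$.

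Suppose that $\Omega_k$ and $F_k$ are given. Let $\rho_k(x)$ be the supremum of the radii $r\in[0,1/k]$ such that the open ball $B(x,r)$ is contained in $\Omega_k$ and the oscillation of $DF_k$ on this ball is at most $1/k$. The function $\rho_k$ is $1$-Lipschitz on $\R^d$, and is positive exactly on $\Omega_k$. On $\Omega_k$, define
\[
A_k=A(DF_k,\lambda_k,O_k).
\]
This matrix field is smooth, because $\|DF_k\|<\lambda_k$, and $\|A_k\|\leq4$.

Apply Lemma \ref{lem:local} on $\Omega_k$, with $\eta=\ep_k/8$ and with $\omega$ sufficiently small. We obtain $\Omega_{k+1}$ and $V_k$ such that, on $\Omega_k$,
\begin{equation}\label{eq:small}
|A_kV_k|\leq2^{-k}\min_{j\leq k}\rho_j,\qquad\|D(A_kV_k)-A_kDV_k\|\leq\ep_k/2 .
\end{equation}
The second inequality holds wherever $V_k$ is differentiable; its left-hand side is bounded by $|V_k|$ times a continuous function depending only on $A_k$.

Put $F_{k+1}=F_k+A_kV_k$ on $\Omega_k$, and $F_{k+1}=F_k$ elsewhere. By \eqref{eq:small} this map is continuous, and it is smooth on $\Omega_{k+1}$. At almost every point of $\Omega_k$, there is $W\in\W$ such that $DF_{k+1}$ is within $4\eta+\ep_k/2=\ep_k$ of $DF_k+A_kW$. Item (1) of Lemma \ref{lem:matrix} and (G) give
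\[
\Lip(F_{k+1})\leq\lambda_k+\ep_k<\lambda_{k+1},
\]
which completes the induction.

By \eqref{eq:small}, the maps $F_k$ converge uniformly to a $2$-Lipschitz map $F$, and
\[
|F-F_k|\leq2^{1-k}\rho_k\quad\text{on }\R^d .
\]
Suppose that $F$ is differentiable at some $x\in N$, with derivative $M$. Put $r_k=\rho_k(x)/2$, so that $0<r_k\to0$. For $|y-x|\leq r_k$ we have $\rho_k(y)\leq3r_k$, and so
\[
|F(y)-F(x)-DF_k(x)(y-x)|\leq\Big(\frac1k+12\cdot2^{-k}\Big)r_k .
\]
It follows that $DF_k(x)\to M$.

Let $O$ be given by Item (2) of Lemma \ref{lem:matrix} for $M$ and $\lambda=2$, and choose a subsequence along which $O_k\to O$. Along it, $A_k(x)\to A(M,2,O)$. So all the singular values of $A_k(x)$ are eventually at least $1$. Since $x\in\Omega_{k+1}$, we have $\dv V_k(x)\geq1/2$, hence $\|DV_k(x)\|\geq1/(2d)$. By \eqref{eq:small}, for all large $k$ in the subsequence,
\[
\|DF_{k+1}(x)-DF_k(x)\|\geq\frac1{2d}-\frac{\ep_k}2 .
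\]
This contradicts the convergence of $DF_k(x)$. So $F$ is differentiable at no point of $N$.
\end{proof}

\end{document}
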